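\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title{On the Friedlander--Milnor conjecture in degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
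We prove the Friedlander--Milnor conjecture for $\SL_2$ in degree four, over every algebraically closed field and at every prime $\ell$ invertible in it. In particular, the fourth integral homology group of the discrete group $\SL_2(\CC)$ is divisible. Outside characteristic $2$, we deduce the conjecture in degree four for every connected linear algebraic group with no factor of type $G_2$, and in degree five for a class of groups that includes $F_4$, $E_6$, $E_7$ and $E_8$. The main step extends cohomology classes from $\GL_2$ to $\GL_3$ by means of triples of flags in the projective plane. We apply the result to the homotopy orbits of the classifying space for commutativity.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. Regarding $G(k)$ as a discrete group, one has a comparison map
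\begin{equation}\label{eq:eps}
\epsilon^*:H^i_{\et}(BG,\ZZ/\ell)\longrightarrow H^i(G(k),\ZZ/\ell).
\end{equation}
The Friedlander--Milnor conjecture \cite{FM84,Mil83} predicts that it is bijective. For $k=\CC$, this says that every mod-$\ell$ characteristic class of flat $G(\CC)$-bundles depends only on the underlying topological bundle.

Friedlander and Mislin proved the conjecture for $k=\bar\FF_p$. Okay and Williams \cite{OW} applied their theorem to centralizers, and so compared the homotopy orbits of the conjugation action on the classifying spaces for commutativity $B(\ZZ,G(\bar\FF_p))$ and $B(\ZZ,G(\CC))$. The present paper began with the question of whether $\bar\FF_p$ can be replaced there by another field, for instance by $\CC$ made discrete. Since $BG$ is a retract of the space of homotopy orbits, one has to confront the conjecture itself.

Over a general field $k$, the known cases are essentially those of solvable groups \cite{Mil83}, of low degrees, and of classical groups in a stable range. Suslin \cite{Sus83,Sus84} settled the case of $\GL_\infty$. The range in which this controls $\GL_n$ was improved by Mirzaii \cite{Mir07} and then by Galatius, Kupers and Randal-Williams \cite{GKRW}. For $\SL_2$ these results stop at degree three, a case that goes back to Dupont and Sah \cite{DS82} and rests on the distribution relations for the dilogarithm. To our knowledge, degree four has remained open since then. Arguments for the general conjecture have been proposed \cite{Mor11,Amr15}, but we know of none that is accepted as complete, and we do not use them.

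We settle this case. By Theorem \ref{main}, the map \eqref{eq:eps} is bijective for $\SL_2$ in degree four, that is,
\[
H_4(\SL_2(k),\ZZ/\ell)\cong\ZZ/\ell
\]
for all $k$ and $\ell$ as above, including $\ell=2$. If the characteristic is not $2$, the same theorem gives the conjecture in degrees $i\le4$ for every connected $G$ with no simple factor of type $G_2$. It gives degree five as well when there is, in addition, no factor of type $C_n$, $n\ge1$. The divisibility of $H_4(\SL_2(\CC),\ZZ)$ is a case of Corollary \ref{divisible}, and the consequence for $B(\ZZ,G)$ is Corollary \ref{bcom}. We do not prove the conjecture in all degrees. Remark \ref{limit} says where the method stops.

The main idea is as follows. A degree-four class of $\PGL_2(k)$ that violates the conjecture is, up to a finite ambiguity, a function of five distinct points on a projective line. The obstruction to extending it to $\GL_3(k)$ lives on triples of flags in the plane. Seen from any one of its points, such a triple marks only four lines, and so the obstruction vanishes. This is Theorem \ref{extension}. As degree four is stable for $\GL_3$, it follows that $H_4(\SL_2(k),\ZZ/\ell)$ is finite. Buildings carry this finiteness to other groups, and Theorem \ref{criterion} shows that finiteness implies the conjecture.

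A triple of flags is a triangle with a point on each side, the configuration that Goncharov \cite{Gon95} attaches to the trilogarithm. Rationally, the corresponding part of the rank filtration of $K$-theory is analysed by Kupers, Rudenko and Sierra \cite{KRS}. We do not use their results. Our use of the join of two buildings follows the use of the tensor square of the Steinberg module in \cite{GKRW}. The passage from rigidity to \'etale cohomology is modelled on Jardine's argument \cite{Jar86}. Related reformulations of the conjecture can be found in \cite{Knu01,Bek}.

\section{Preliminaries}

Throughout, $k$ is algebraically closed and $\ell$ is invertible in $k$. Homology and cohomology have coefficients in $\FF_\ell=\ZZ/\ell$ unless others are shown. For a group $\Gamma$ acting on a space $Y$, we write $Y_{h\Gamma}=E\Gamma\times_\Gamma Y$, and $H_*^\Gamma(Y)$ and $H^*_\Gamma(Y)$ denote its homology and cohomology. The \emph{simple factors} of a linear algebraic group are the simply connected simple groups occurring in the semisimple quotient of its identity component.

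\subsection{Known cases and stability}

We use the following three results.

\begin{thm}[\cite{FM84}]\label{FM}
For connected $G$, the map \eqref{eq:eps} is injective in all degrees. It is bijective when $k=\bar\FF_p$.
\end{thm}

\begin{thm}[\cite{Sus83,Sus84,GKRW}]\label{stable}
One has $H_*(\GL_\infty(k))\cong H_*(BU)$, and
\[
H_d(\GL_n(k),\GL_{n-1}(k))=0\qquad\text{for }d<5n/3.
\]
In particular, $H_i(\GL_n(k))\cong H_i(BU)$ if $n=2$ and $i\le3$, or if $n\ge3$ and $i\le5$.
\end{thm}

\begin{thm}[\cite{Cat07}]\label{orthogonal}
If $k$ has characteristic other than $2$, then $H_i(\Or_n(k),\ZZ)\to H_i(\Or_{n+1}(k),\ZZ)$ is bijective for $i<n$ and surjective for $i=n$.
\end{thm}

\subsection{A finiteness condition}

\begin{defn}
A linear algebraic group $G$ is \emph{$N$-finite} over $k$ if $H_i(G(k))$ is finite for all $i\le N$.
\end{defn}

\begin{lem}\label{devissage}
\begin{enumerate}
\item If $D\subset G$ is central and diagonalizable, then $G$ is $N$-finite if and only if $G/D$ is.
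\item If the simple factors $G_j$ of $G$ are $N$-finite, then so is $G$. If moreover $G$ is connected and reductive, then $\bigoplus_j H_{N+1}(G_j(k))\to H_{N+1}(G(k))$ has finite cokernel.
\end{enumerate}
\end{lem}

\begin{proof}
The group $A=D(k)$ is an extension of a uniquely $\ell$-divisible group by a finite sum of finite cyclic groups and copies of $\ZZ/\ell^\infty$. Hence $K(A,1)$ and $K(A,2)$ have finite homology in each degree. Part (1) follows from the spectral sequences of the fibrations
\[
BA\to BG(k)\to B(G/D)(k),\qquad BG(k)\to B(G/D)(k)\to K(A,2),
\]
both of which have trivial monodromy.

A connected reductive group is a finite central quotient of the product of a torus with its simple factors. For such a group, (2) follows from the K\"unneth formula and the second fibration. The $k$-points of a connected unipotent group have no reduced mod-$\ell$ homology, so the unipotent radical may be ignored. A finite group of components is handled by the Hochschild--Serre spectral sequence.
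\end{proof}

\section{Extending classes from $\GL_2$ to $\GL_3$}

In this section $\Gamma=\PGL_2(k)$. We single out a subspace of finite codimension in $H^4(\Gamma)$ and show that its elements, pulled back to $\GL_2(k)$, extend to $\GL_3(k)$.

\subsection{Configurations on a line}

Let $X$ be the simplicial complex whose simplices are all the nonempty finite subsets of $\PP^1(k)$, and let $X^{(j)}$ be its $j$-skeleton. Thus $X$ is contractible, and $X^{(3)}$ is made of the sets of at most four points. Define
\[
I=\ker\big(H^4(\Gamma)\to H^4_\Gamma(X^{(3)})\big).
\]

\begin{lem}\label{codim}
The subspace $I$ has finite codimension in $H^4(\Gamma)$.
\end{lem}

\begin{proof}
Dually, we show that $H_4^\Gamma(X^{(3)})\to H_4(\Gamma)$ has finite image. The complex $X^{(2)}$ has three orbits of simplices. Their stabilizers are a Borel subgroup, the normalizer of a maximal torus, and $\Sigma_3$. Therefore $H_4^\Gamma(X^{(2)})$ is finite. Next,
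\[
H_4^\Gamma(X^{(3)},X^{(2)})=\bigoplus_\sigma H_4^{\Gamma_\sigma}(\sigma,\partial\sigma),
\]
where $\sigma$ runs over representatives of the orbits of $3$-simplices. The stabilizers $\Gamma_\sigma$ are finite. Apart from finitely many values of the cross-ratio, $\Gamma_\sigma$ is the four-group of double transpositions of $\sigma$. If $\ell$ is odd, the corresponding summands vanish and we are done.

Let $\ell=2$, so that the characteristic is not $2$. A four-group $V=\Gamma_\sigma$ acts on $\sigma$ as on the unit ball in the sum of its three nontrivial real characters. The map
\[
H_4(V)=H_4^V(\sigma)\to H_4^V(\sigma,\partial\sigma)\cong H_1(V)
\]
is dual to multiplication by the Euler class $ab(a+b)$ in $H^*(V)=\FF_2[a,b]$, so it is surjective. Consequently, $H_4^\Gamma(X^{(3)})$ is spanned by a finite subspace together with the images of these groups $H_4^V(\sigma)$. All four-groups in $\Gamma$ are conjugate, so the latter all have the same finite image in $H_4(\Gamma)$.
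\end{proof}

\subsection{Triples of flags}

Let $\Delta$ be the incidence graph of the projective plane $\PP^2(k)$. Its vertices are the points and the lines, and its edges are the flags $p\in L$. Consider the join
\[
Z=\Delta*\Delta*\Delta
\]
with the diagonal action of $\GL_3(k)$. Since $\Delta$ is connected, $Z$ is $4$-connected. A vertex of $Z$ is a point or a line, given one of three colours. A maximal simplex is a triple of flags $p_i\in L_i$, $i=1,2,3$, in arbitrary position. When we speak of the points and lines of a simplex, we disregard colours.

To a point $p$ attach the pencil $\Lambda_p$ of lines through $p$, and to a line $L$ attach the set $\Lambda_L$ of its points. These are projective lines over $k$. If $p\notin L$, the perspectivity $M\mapsto M\cap L$ is a projective isomorphism $\Lambda_p\to\Lambda_L$.

Let $Z_0\subset Z$ be the subcomplex of simplices having at most one point and at most one line, with the point off the line if both occur. A simplex $\tau$ of $Z_0$ has a well-defined projective line $\Lambda_\tau$, namely $\Lambda_v$ for any vertex $v$ of $\tau$, the two possible choices being identified by the perspectivity. An inclusion $\tau\subset\tau'$ in $Z_0$ gives an isomorphism $\Lambda_\tau\cong\Lambda_{\tau'}$, and these isomorphisms are compatible with composition.

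\begin{defn}
Let $p$ be a point of a simplex $\sigma$ of $Z$. Define $S(p,\sigma)\subset\Lambda_p$ to be the set of those lines through $p$ that
\begin{enumerate}
\item[(a)] are lines of $\sigma$, or
\item[(b)] contain a point of $\sigma$ other than $p$, or
\item[(c)] contain the intersection of two distinct lines of $\sigma$, neither of which contains $p$.
\end{enumerate}
For a line $L$ of $\sigma$, define $S(L,\sigma)\subset\Lambda_L$ by the projectively dual conditions.
\end{defn}

These sets are compatible with the action of $\GL_3(k)$, and they grow with $\sigma$.

\begin{lem}\label{four}
Let $\sigma$ be a simplex of $Z$, and let $v$ be a point or a line of $\sigma$.
\begin{enumerate}
\item The set $S(v,\sigma)$ has at most four elements.
\item It is nonempty unless $\sigma$ lies in $Z_0$.
\item If $p$ and $L$ belong to $\sigma$ and $p\notin L$, the perspectivity maps $S(p,\sigma)$ onto $S(L,\sigma)$.
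\end{enumerate}
\end{lem}

\begin{proof}
By duality we may take $v$ to be a point $p$.

For (1), we may assume that $\sigma$ is a triple of flags $p_i\in L_i$ with $p=p_1$. Each flag contributes at most one line under (a) and (b) together, since if $p\in L_i$ and $p_i\ne p$, the line joining $p$ to $p_i$ is $L_i$. Only the pair $L_2,L_3$ can contribute under (c).

For (2), if $S(p,\sigma)$ is empty, then $\sigma$ has no other point, no line through $p$, and at most one line missing $p$.

For (3), let $M\in S(p,\sigma)$ and put $x=M\cap L$. In case (a), $x$ lies on a line of $\sigma$ other than $L$. In case (b), $M$ joins $p$ to a point $p'$ of $\sigma$. Either $p'\in L$, and then $x=p'$, or $x$ lies on the line joining two distinct points of $\sigma$ that are both off $L$. In case (c), note that at most two lines of $\sigma$ miss $p$, because a line of the same colour as $p$ contains $p$. So $L$ is one of the two lines in (c), and $x$ is its intersection with the other. In every case $x\in S(L,\sigma)$. The opposite inclusion is dual.
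\end{proof}

By (3), for a face $\tau\subset\sigma$ with $\tau$ in $Z_0$, there is a well-defined subset $S(\tau,\sigma)\subset\Lambda_\tau$. It is preserved by the isomorphisms $\Lambda_\tau\cong\Lambda_{\tau'}$ for $\tau\subset\tau'\subset\sigma$ with $\tau'$ in $Z_0$.

\subsection{The extension theorem}

Write $\pi:\GL_2(k)\to\Gamma$ for the projection.

\begin{thm}\label{extension}
For every $u\in I$, the class $\pi^*u$ lies in the image of the restriction map $H^4(\GL_3(k))\to H^4(\GL_2(k))$.
\end{thm}

\begin{proof}
Put $G=\GL_3(k)$. Let $\hat\sigma$ denote the barycentre of a simplex $\sigma$ of $Z$. For $\tau$ in $Z_0$, let $U_\tau$ be the open star of $\hat\tau$ in the barycentric subdivision of $Z$. The union $U$ of the $U_\tau$ is a $G$-invariant open neighbourhood of $Z_0$. Several of the $U_\tau$ meet only if the corresponding simplices form a chain. The isomorphisms $\Lambda_\tau\cong\Lambda_{\tau'}$ therefore glue the products $U_\tau\times\Lambda_\tau$ to a $G$-equivariant bundle of projective lines over $U$, with discrete structure group $\Gamma$. Let
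\[
f:U_{hG}\to B\Gamma
\]
be its classifying map.

We claim that the associated bundle with fibre $X^{(3)}$ has a $G$-equivariant section over $U\setminus Z_0$. A point $z\in U_\tau\setminus Z_0$ has a unique expression
\[
z=\sum_{j=0}^m t_j\hat\sigma_j,\qquad \sigma_0\subsetneq\dots\subsetneq\sigma_m,\quad t_j>0,\quad \sum_j t_j=1,
\]
and $\tau$ is one of the $\sigma_j$. The set $J$ of indices $j$ with $\sigma_j$ outside $Z_0$ contains $m$, and $\tau\subset\sigma_j$ for all $j\in J$. By Lemma \ref{four}(2), each $S(\tau,\sigma_j)$ with $j\in J$ is a simplex in the copy of $X$ built on $\Lambda_\tau$. Let $b_j$ be its barycentre, and set
\[
s(z)=\frac{\sum_{j\in J}t_jb_j}{\sum_{j\in J}t_j}.
\]
This is a point of the simplex $S(\tau,\sigma_m)$, which has dimension at most three by Lemma \ref{four}(1). By Lemma \ref{four}(3), it does not depend on the choice of $\tau$. The formula is equivariant, and it is continuous on the intersection of $U_\tau\setminus Z_0$ with each closed simplex of the subdivision. This proves the claim.

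Thus the restriction of $f$ to $(U\setminus Z_0)_{hG}$ lifts to $(X^{(3)})_{h\Gamma}$. Since $u\in I$, the class $f^*u$ vanishes in $H^4_G(U\setminus Z_0)$. The Mayer--Vietoris sequence for the open cover of $Z$ by $U$ and $Z\setminus Z_0$ now gives a class $\tilde u\in H^4_G(Z)$ restricting to $f^*u$ on the first set and to zero on the second. As $Z$ is $4$-connected, $H^4_G(Z)=H^4(G)$.

The subgroup $\GL_2(k)$ fixes a vertex of $Z_0$ given by the point $p=\langle e_3\rangle$, and it acts on $\Lambda_p=\PP(k^3/p)$ through $\pi$. Restricting to this vertex, we find that $\tilde u|_{\GL_2(k)}=\pi^*u$.
\end{proof}

\section{Mod-$\ell$ homology of $G(k)$}

\subsection{Rank one}

\begin{thm}\label{rankone}
The group $\SL_2$ is $4$-finite over $k$.
\end{thm}

\begin{proof}
By Theorem \ref{stable} and Lemma \ref{devissage}(1), $\PGL_2$ is $3$-finite. The spectral sequence of the central extension $\pi$ then shows that the kernel of $\pi^*$ on $H^4(\PGL_2(k))$ is finite. The group $H^4(\GL_3(k))$ is finite by Theorem \ref{stable}, so $\pi^*I$ is finite by Theorem \ref{extension}. Hence $I$ is finite, and so is $H^4(\PGL_2(k))$ by Lemma \ref{codim}. Apply Lemma \ref{devissage}(1) once more.
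\end{proof}

\subsection{Higher rank}

In what follows we count $A_1$ as $C_1$ and $B_2$ as $C_2$.

\begin{pro}\label{higher}
Let $G$ be a simple group over $k$, not of type $G_2$. If the characteristic is $2$, assume that $G$ is simply laced. Then $G$ is $4$-finite. If $G$ is not of type $C_n$ for any $n\ge1$, then it is $5$-finite.
\end{pro}

\begin{proof}
The isogeny type is irrelevant by Lemma \ref{devissage}. Type $A_1$ is Theorem \ref{rankone}, and groups of type $A_n$ with $n\ge2$ are $5$-finite by Theorem \ref{stable}. For type $B_2$, the group $\Or_4$ is $4$-finite because its simple factors are copies of $\SL_2$. By Theorem \ref{orthogonal}, so is $\Or_5=\SO_5\times\{\pm1\}$, and therefore so is $\SO_5$.

Now let $G$ have rank $r\ge3$, and argue by induction on $r$. The Tits building $\Delta_G$ is $(r-2)$-connected by the Solomon--Tits theorem, so $Y=\Delta_G*\Delta_G$ is $(2r-2)$-connected. Hence
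\[
H_i^{G(k)}(Y)\to H_i(G(k))
\]
is surjective for $i\le5$. By the Bruhat decomposition, $Y$ has finitely many orbits of simplices. The stabilizer of a simplex fixes it pointwise, and is an intersection $P\cap Q$ of two parabolic subgroups, at least one of them proper. The reductive quotient of $P\cap Q$ is a proper Levi subgroup of $G$. Its simple factors have smaller rank and satisfy the hypotheses of the proposition. All stabilizers are therefore $4$-finite, and the spectral sequence of the skeletal filtration of $Y$ shows that $G$ is $4$-finite.

The same spectral sequence shows that $H_5(G(k))$ is spanned by a finite subspace and the images of the fifth homology of the vertex stabilizers, which are the maximal parabolic subgroups. By Lemma \ref{devissage}(2) and induction, it is spanned by a finite subspace and the images of finitely many groups $H_5(M(k))$, where $M$ is a simple factor of rank at most two of a standard Levi subgroup.

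Suppose $G$ is not of type $C_n$. Each node of its Dynkin diagram belongs to a subdiagram of type $A_2$ or $B_2$. Each subdiagram $B_2$ lies in a subdiagram $B_3$, and there we have the inclusions $\Spin_5\subset\Spin_6\subset\Spin_7$. Thus every map $M\to G$ above factors through a group of type $A_2$ or $A_3$. These are $5$-finite, so $G$ is too.
\end{proof}

\section{Finiteness and \'etale cohomology}

Fix a split connected reductive group $G$, a characteristic $p\ge0$ different from $\ell$, and an integer $N$. Throughout this section, assume that $G$ is $N$-finite over every algebraically closed field of characteristic $p$.

\subsection{Change of field}

\begin{lem}\label{rigid}
For algebraically closed fields $k\subset K$ of characteristic $p$, the map $H_i(G(k))\to H_i(G(K))$ is bijective for $i\le N$.
\end{lem}

\begin{proof}
Any chain in the bar complex of $G(K)$ is defined over a finitely generated $k$-subalgebra $A\subset K$. Such an algebra has a $k$-point, which proves injectivity.

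Let $z$ be an $i$-cycle defined over $A$, put $Y=\Spec A$, and write $z(y)$ for its specialization at a point $y$. Choose an algebraically closed field $\Omega\supset k$ over which $Y$ has infinitely many independent generic points $y_1,y_2,\dots$. Since $H_i(G(\Omega))$ is finite, $z(y_a)-z(y_b)$ is a boundary for some $a\ne b$. A bounding chain is defined over a finitely generated subalgebra $A'\subset\Omega$ containing $A\otimes_kA$. The image of $\Spec A'$ contains a dense open set $V\subset Y\times Y$. Every $(y,y')\in V(K)$ lifts to a $K$-point of $A'$, so $z(y)$ and $z(y')$ are homologous in $G(K)$.

Take for $y$ the generic point given by $A\subset K$. There is a point $y'\in Y(k)$ with $(y,y')\in V(K)$, and so $z$ is homologous to a cycle of $G(k)$.
\end{proof}

\subsection{The generic nerve}

The usual argument from rigidity to the conjecture requires henselian local rings. In order to make do with fields, we pass through the generic points of the nerve of $G$.

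\begin{thm}\label{criterion}
The map \eqref{eq:eps} is bijective for $i\le N$ over every algebraically closed field $k$ of characteristic $p$.
\end{thm}

\begin{proof}
If $p>0$, this follows from Theorem \ref{FM}, Lemma \ref{rigid}, and the invariance of \'etale cohomology under extension of algebraically closed fields. Let $p=0$. By Theorem \ref{FM}, it suffices to show that every $c\in H^i(G(k))$ with $i\le N$ is in the image of $\epsilon^*$.

\smallskip
\emph{Step 1.} Let $B_\bullet$ be the simplicial scheme with
\[
B_n=\coprod_{x\in G^n}\Spec\kappa(x),
\]
the union being over all scheme-theoretic points of the $n$-th term of the nerve of $G$. It contains the nerve of $G(k)$. We claim that $c$ extends to a class $\tilde c\in H^i_{\et}(B_\bullet)$.

Consider the \'etale site whose objects are disjoint unions of spectra of finitely generated field extensions of $k$. On this site $B_n$ represents $G^n$. Hence $H^i_{\et}(B_\bullet)$ is the group of morphisms $C\to\FF_\ell[i]$ in the derived category of sheaves, where $C$ is the sheafification of the bar complex $K\mapsto C_*(G(K))$. Isomorphisms of sheaves are detected at the algebraic closures of the fields $K$. By Lemma \ref{rigid}, the map from the constant complex $C_*(G(k))$ to $C$ is thus an isomorphism on homology sheaves in degrees at most $N$. Morphisms to $\FF_\ell[i]$ depend only on the truncation to homological degrees at most $i$. The claim follows.

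The face maps of the nerve are dominant, so the generic points $\eta_n\in G^n$ form a semi-simplicial subscheme $\eta_\bullet\subset B_\bullet$. Let $c_\eta$ be the restriction of $\tilde c$ to it.

\smallskip
\emph{Step 2.} For a $k$-algebra $A$ and $q\ge0$, let $W_q(A)$ be the affine scheme obtained from $G^{q+1}_A$ by inverting every function that vanishes identically on no fibre over $\Spec A$. Omitting coordinates makes $W_\bullet(A)$ a semi-simplicial scheme. It is functorial in $A$, and its coordinate rings commute with filtered colimits. The group $G(A)$ acts on it by left translation, and
\[
(h_0,\dots,h_q)\mapsto(h_0^{-1}h_1,\dots,h_{q-1}^{-1}h_q)
\]
defines a natural $G(A)$-invariant map $\rho:W_\bullet(A)\to\eta_\bullet$.

If $A$ is strictly henselian, then $W_\bullet(A)$ has the \'etale cohomology of a point. Indeed, fix $m$. Up to level $m+1$, the object $W_\bullet(A)$ is the cofiltered limit of the semi-simplicial systems $V_\bullet$ of principal open sets $V_q\subset G_A^{q+1}$ that meet the closed fibre. Given $V_\bullet$, use the density of $G(k)$ in the closed fibre of $G_A$ to choose $h\in G(k)$ such that $\{h\}\times G^q$ meets $V_q$ in the closed fibre for every $q\le m+1$. Since $A$ is local, $h$ is a section of $V_0$. There is then a smaller system $V'_\bullet$ with $\{h\}\times V'_q\subset V_{q+1}$ for $q\le m$. Prefixing $h$ gives a homotopy, in these degrees, from the inclusion $V'_\bullet\to V_\bullet$ to a map of cochain complexes that factors through the cochains of $\Spec A$. So every reduced class of degree less than $m$ dies in the limit, and $m$ was arbitrary.

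\smallskip
\emph{Step 3.} Choose a functorial complex $R\Gamma$ computing \'etale cohomology, and put
\[
D(A)=R\Gamma(W_\bullet(A),\FF_\ell).
\]
This is a complex of presheaves with $G$-action on the big \'etale site of affine $k$-schemes of finite type. By Step 2, its sheafification is a resolution of $\FF_\ell$. A cocycle representing $c_\eta$ pulls back along $\rho$ to a $G$-invariant cocycle of $D$. We obtain a morphism
\[
\FF_\ell\to D[i]\simeq\FF_\ell[i]
\]
in the derived category of sheaves with $G$-action, that is, a class $c'\in H^i_{\et}(BG)$. The map $\epsilon^*$ is induced by the exact functor of sections over $\Spec k$. Therefore $\epsilon^*c'$ corresponds to $\rho^*c_\eta$ under the isomorphism
\[
H^i(G(k))\xrightarrow{\ \cong\ }H^i_{G(k)}(W_\bullet(k)).
\]

It remains to see that $c$ also corresponds to $\rho^*c_\eta$. The scheme $W_q(k)$ is the generic point of $G^{q+1}$. The homotopy orbits of $W_\bullet(k)$ are given by the schemes $G(k)^n\times W_q(k)$, and these map to $B_{n+q+1}$ by
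\[
(g_1,\dots,g_n;h_0,\dots,h_q)\mapsto(g_1,\dots,g_n,h_0,h_0^{-1}h_1,\dots,h_{q-1}^{-1}h_q).
\]
Composing with the front $n$-face gives the projection to the nerve of $G(k)$, and composing with the back $q$-face gives $\rho$. For any simplicial object $B_\bullet$, the front and back augmentations of the bisimplicial object $(B_{n+q+1})_{n,q}$ induce the same map in cohomology. Applying this to $\tilde c$, we conclude that $\epsilon^*c'=c$.
\end{proof}

\section{Applications}

\subsection{The Friedlander--Milnor conjecture}

\begin{thm}\label{main}
Let $G$ be a connected linear algebraic group over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$. Assume that $G$ has no simple factor of type $G_2$ and, if the characteristic is $2$, that its simple factors are simply laced. Then
\[
\epsilon^*:H^i_{\et}(BG,\ZZ/\ell)\to H^i(G(k),\ZZ/\ell)
\]
is an isomorphism for $i\le4$. If in addition $G$ has no simple factor of type $C_n$, $n\ge1$, it is an isomorphism for $i=5$.
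\end{thm}

\begin{proof}
Dividing by the unipotent radical changes neither side, so we may take $G$ to be reductive, and hence defined and split over the prime field. By Proposition \ref{higher} and Lemma \ref{devissage}, it is $4$-finite, respectively $5$-finite, over every algebraically closed field of the given characteristic. Apply Theorem \ref{criterion}.
\end{proof}

For a complex algebraic group $G$, we now write $G$ also for the Lie group $G(\CC)$, and $G^\delta$ for the same group made discrete. Then $\epsilon^*$ is induced by $BG^\delta\to BG$.

\begin{cor}\label{divisible}
Let $G$ be a simply connected complex simple group, not of type $G_2$. Then $H_4(G^\delta,\ZZ)$ is divisible.
\end{cor}

\begin{proof}
The map $H_4(G^\delta,\ZZ)\to H_4(BG,\ZZ)\cong\ZZ$ is zero, because the real characteristic classes of a flat $G$-bundle vanish in positive degrees \cite{Mil83}. Hence the subgroup $H_4(G^\delta,\ZZ)/\ell$ of $H_4(G^\delta,\ZZ/\ell)$ maps to zero in $H_4(BG,\ZZ/\ell)$. By Theorem \ref{main} it is zero, for every $\ell$.
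\end{proof}

We also obtain the first vanishing result on the boundary $d=5n/3$ of the range in Theorem \ref{stable}.

\begin{cor}
One has $H_5(\GL_3(k),\GL_2(k))=0$.
\end{cor}

\begin{proof}
The group $H_5(\GL_3(k))$ vanishes by Theorem \ref{stable}. By Theorem \ref{main}, $H^4(\GL_2(k))$ is spanned by $c_1^2$ and $c_2$, so $H_4(\GL_2(k))\to H_4(\GL_3(k))$ is injective.
\end{proof}

\begin{rem}\label{limit}
To treat $\SL_2$ in degree five in the same way, one would use four flags and would need at most five marked lines through each of their points. Four flags in general position mark seven. For $G_2$, the join of two buildings is only $2$-connected, and we have no substitute for Theorem \ref{orthogonal}. We leave both cases open.
\end{rem}

\subsection{The classifying space for commutativity}

Recall from \cite{ACT12,OW} that $B(\ZZ,G)$ is the realization of the simplicial space $\Hom(\ZZ^\bullet,G)$ of commuting tuples. Restricting to tuples of elements of order dividing $\ell^j$, and taking the colimit over $j$, gives a space $B(\ZZ_\ell,G)$ mapping to it.

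\begin{cor}\label{bcom}
Let $G$ be $\GL_n(\CC)$, $\SL_n(\CC)$, $\Sp_{2n}(\CC)$ or $\SO_n(\CC)$. For every prime $\ell$, the natural map
\[
EG^\delta\times_{G^\delta}B(\ZZ,G^\delta)\to EG\times_GB(\ZZ,G)
\]
is an isomorphism on mod-$\ell$ homology in degrees at most four, and is surjective in degree five.
\end{cor}

\begin{proof}
We first replace $\ZZ$ by $\ZZ_\ell$ on both sides. For a maximal compact subgroup $K\subset G$, the map $B(\ZZ_\ell,K)\to B(\ZZ,K)$ is a mod-$\ell$ equivalence by \cite[Section 4]{OW}. The same then holds for $G$, since $\Hom(A,K)\to\Hom(A,G)$ is a homotopy equivalence for every finitely generated abelian group $A$ \cite{PS13}.

On the discrete side, every commuting tuple lies in a smallest Zariski closed abelian subgroup. Hence $B(\ZZ,G^\delta)$ is the homotopy colimit of the spaces $BA^\delta$ over the discrete poset of such subgroups $A$. Likewise, $B(\ZZ_\ell,G^\delta)$ is the homotopy colimit of the spaces $BA_\ell$, where $A_\ell\subset A^\delta$ is the $\ell$-primary torsion subgroup. Each $A$ has a divisible subgroup of finite index, so $A/A_\ell$ is uniquely $\ell$-divisible. Thus $BA_\ell\to BA^\delta$ is a mod-$\ell$ equivalence.

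For a finite abelian $\ell$-group $A$, the space $\Hom(A,G)$ is a finite disjoint union of orbits $G/C$. The map on homotopy orbits is the disjoint union of the maps $BC^\delta\to BC$. The simple factors of these centralizers $C$ are classical. By Theorems \ref{main} and \ref{FM}, the relative homology of $BC^\delta\to BC$ vanishes in degrees at most five when $C$ is connected. It then does so in general, by the spectral sequence of a finite covering. This vanishing passes to the colimit over $j$ and to the geometric realization.
\end{proof}

\end{document}
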